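\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{lab}[prop]{}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\subset}{\subseteq}

\begin{document}

\title[Projective normality on general curves]
{Projective normality of linear series\\ with small Brill--Noether number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a general curve of genus $g$, and let
$\Delta=\binom{r+2}2-(2d+1-g)$ be positive. We show that the line
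bundles in $W^r_d(C)$ which are not quadratically normal have
codimension at least $\lfloor\sqrt{\Delta/8}\rfloor$. As a bound in
terms of $\Delta$ alone, this is optimal up to a constant factor. It
follows that every $g^r_d$ on $C$ is projectively normal once
$\Delta\ge8(\rho+1)^2$, where $\rho$ is the Brill--Noether number. For
each value of $\rho$, this proves the strong maximal rank conjecture
of Aprodu and Farkas, for hypersurfaces of all degrees, for all but
finitely many triples $(g,r,d)$ with $\Delta>0$.
\end{abstract}

\maketitle

%-------------------------------------------------------------------%

\section{Introduction}

A linear series $(L,W)$ of degree $d$ and dimension $r$ on a curve $C$
comes with multiplication maps $\nu_n\colon\sfS^nW\to H^0(C,L^n)$,
whose kernels are the equations of the image of $C$ in $\P^r$. If both
the curve and the series are general, these maps have maximal rank by
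a theorem of Larson \cite{la}; for $n=2$ see also Ballico \cite{ba}
and Jensen and Payne \cite{jp}. Applications to the moduli space of
curves need more, namely control over \emph{every} series on a general
curve. Put
$$s=g-d+r,\qquad\rho=g-(r+1)s,\qquad\Delta=\binom{r+2}2-(2d+1-g),$$
where $g$ is the genus. The strong maximal rank conjecture of Aprodu
and Farkas \cite[\S\,5]{af} asserts that, for $C$ general, $s\ge0$ and
$0\le\rho<r-2$, the series for which $\nu_n$ does not have maximal
rank form a locus of the expected dimension. For $n=2$ this dimension
is $\rho-1-|\Delta|$, a negative value meaning that the locus is
empty.

For $\rho=0$ the conjecture follows from Larson's theorem, since
monodromy permutes the series transitively \cite{eh2}. Few cases with
$\rho>0$ are known. Two cases with $\Delta<0$, in genus $22$ and $23$,
were proved by Farkas, Jensen and Payne \cite{fjp1} and by Liu,
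Osserman, Teixidor i Bigas and Zhang \cite{lotz}, and they underlie
the proof that the corresponding moduli spaces are of general type.
For existence results and for small $r$ we refer to Cotterill, Gonzalo
and Zhang \cite{cgz}, Lian \cite{li} and Robu \cite{ro}. The last
paper also surveys the known cases.

In the surjective range $\Delta>0$, the cases $s\le1$ follow from the
theorem of Green and Lazarsfeld \cite{gl}. Voisin \cite{vo} studied
the residuals of minimal pencils, and showed that surjectivity can
fail on curves satisfying the Petri theorem. Farkas, Jensen and Payne
\cite{fjp2} settled $(g,r,d)=(13,5,16)$. Further information comes
from vector bundles. If $\nu_2$ is not surjective, there is a nonsplit
extension of $L$ by $\omega_C\otimes L^{-1}$ with $r+s+1$ sections.
When it is semistable, the theorem of Teixidor i Bigas \cite{te} gives
$\binom{r+s+2}2\le3g-3$. For fixed $\rho$ and large $r$ this is a
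restriction only if $s\le(2-\sqrt3+o(1))r$, whereas the surjective
range extends to $s=r/2$.

Our main result applies throughout the surjective range. For $C$
general and $s,\rho\ge0$, the locus in $W^r_d(C)$ where $\nu_2$ is not
surjective is empty or has codimension at least
$\lfloor\sqrt{\Delta/8}\rfloor$ (Theorem \ref{main}). In particular, if
$$\Delta\>\ge\>8(\rho+1)^2,$$
then every $g^r_d$ on $C$ is projectively normal, and the conjecture
holds for $(g,r,d)$ and all $n$ (Corollary \ref{normal}). For any
given $\rho$ this covers all but finitely many triples with
$\Delta>0$. We do not prove the full conjecture. It predicts
codimension $\Delta+1$ when $\rho<r-2$, and it also concerns the range
$\Delta\le0$, which is not considered here. Without a restriction on
$\rho$, however, our bound cannot be improved by more than a
factor~$4$ asymptotically (Remark \ref{sharp}).

The theorem is deduced from a statement about polynomials in one
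variable (Theorem \ref{alg}). It bounds from below the number of
independent products in an \emph{arbitrary} space of polynomials that
satisfies gluing conditions at $g$ generic pairs of points
$(\alpha_i,\beta_i)$.

The use of rational nodal curves goes back to Castelnuovo, see
\cite{gh}. We remove the nodes one at a time, by sending them to
infinity. The resulting bookkeeping of degrees is that of limit linear
series \cite{eh1} and of lingering lattice paths \cite{cdpr}. The plan
of going through the products in order of degree, spending one on each
node, is taken from \cite{jp, fjp1, lotz}. What we add is a way of
dealing with arbitrarily many products of the same degree. We retain a
space of linear combinations of them that has constant coefficients
and small codimension. To preserve these two properties we specialize
the ratio $\beta_i/\alpha_i$, either to a root of unity or to zero.

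Section~2 recalls what we need about nodal curves and reduces the
problem to polynomials. Sections~3 and~4 describe how degrees and
products behave when a node is removed. The ratio is specialized in
Section~5, and the induction is carried out in Section~6. Section~7
contains the consequences for general curves.

The ground field $k$ is algebraically closed of characteristic zero.
We write $x_+=\max\{x,0\}$. Given a place of a field, a vector or
polynomial is \emph{integral} if its coefficients lie in the valuation
ring. The \emph{reduction} of a finite-dimensional linear subspace is
the set of images of its integral elements. A subspace and its
reduction have the same dimension, and the rank of an integral matrix
cannot increase under reduction.

%-------------------------------------------------------------------%

\section{Review of rational nodal curves}

\begin{lab}\label{numerics}
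Throughout we fix $g\ge2$, $r\ge1$ and $d$ with $s\ge0$, $\rho\ge0$
and $\Delta>0$, and we put $h=d-g=r-s$. Substituting $g=(r+1)s+\rho$
gives
\begin{equation}\label{delta}
2(\Delta+\rho)\>=\>(r-1)(2h-r).
\end{equation}
Hence $r/2<h\le r$ and $2\Delta\le h^2$. In particular $d>g$, so
$h^0(L^2)=2d+1-g$ for every line bundle $L$ of degree $d$ on a smooth
curve $C$ of genus~$g$. Let $\Sigma(C)\subset W^r_d(C)$ be the closed
set of those $L$ for which there is an $(r+1)$-dimensional subspace
$W\subset H^0(L)$ such that $\sfS^2W\to H^0(L^2)$ is not surjective.
\end{lab}

\begin{lab}
Let $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ be independent variables
over $k$. Let $k=F_0\subset\cdots\subset F_g$, where $F_t$ is an
algebraic closure of $k(\alpha_1,\beta_1,\dots,\alpha_t,\beta_t)$.
Given a set $M\subset\{1,\dots,g\}$, we call a finite-dimensional
subspace $V\subset F_t[z]$ \emph{$t$-admissible} if for each $i\le t$
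there is $(\lambda_i:\lambda_i')\in\P^1(F_t)$ with
\begin{equation}\label{glue}
\lambda_i\,u(\alpha_i)\>=\>\lambda'_i\,u(\beta_i)\qquad(u\in V),
\end{equation}
where $(\lambda_i:\lambda'_i)=(\alpha_i:\beta_i)$ is required for
$i\in M$.

The product of two polynomials is written $uv$, and their product in
the symmetric square is written $u\cdot v$. For scalars $x,y$ we have
a linear form on the symmetric square given by
$$\langle u\cdot v\rangle_{x,y}\>=\>u'(x)v(y)+v'(x)u(y).$$
Over any field $F\supseteq F_t$, let
$\mu_t\colon\sfS^2F[z]\to F[z]\oplus F^{2t}$ be the linear map whose
components are $u\cdot v\mapsto uv$ and the forms
$\langle\ \rangle_{\alpha_i,\beta_i}$ and
$\langle\ \rangle_{\beta_i,\alpha_i}$ for $i\le t$.
\end{lab}

\begin{lab}\label{facts}
Let $C_0$ be the nodal curve over $F_g$ obtained from $\P^1$ by
identifying $\alpha_i$ with $\beta_i$ for all $i$. Let $\calX$ be a
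smoothing of $C_0$ over $F_g[[\tau]]$, and let $C_\eta$ be its
geometric generic fibre. We use the following known facts, which also
hold after a finite extension of the base.
\begin{itemize}
\item[(a)]
The torsion-free sheaves of rank one and degree $d$ on the fibres of
$\calX$ are parametrized by a scheme that is projective over the base
\cite{ak1}.
\item[(b)]
There is a surjective morphism from $(\P^1)^g$ to the special fibre of
this scheme. It sends $((\lambda_i:\lambda'_i))_i$ to the sheaf of
sections of $\calO_{\P^1}(d)$ that satisfy \eqref{glue}, see
\cite{ak2}.
\item[(c)]
If $\calL$ is a flat family of such sheaves on $\calX$, then
$\P(\calL)=\operatorname{Proj}\operatorname{Sym}\calL$ is flat over
the base \cite[\S\,5]{ep}.
\end{itemize}
\end{lab}

\begin{lem}\label{reduce}
Suppose that $\dim\Sigma(C_\eta)\ge N\ge0$. Then there are a set $M$
with $|M|=N$ and a $g$-admissible subspace $V\subset F_g[z]_{\le d}$
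of dimension $r+1$ such that $\dim\mu_g(\sfS^2V)\le2d-g$.
\end{lem}

\begin{proof}
We allow finite extensions of the base without further mention. By
(a), the closure of $\Sigma(C_\eta)$ has a special fibre of dimension
at least $N$, and each closed point of this fibre is the limit of a
point of $\Sigma(C_\eta)$. The preimage of the fibre in $(\P^1)^g$ is
closed of dimension at least $N$, so it projects onto $(\P^1)^M$ for
some $M$ with $|M|=N$. Choose a point of the preimage with coordinates
$(\alpha_i:\beta_i)$ for $i\in M$. The corresponding sheaf $\calL_0$
is the special fibre of a family $\calL$ whose generic fibre $L$ lies
in $\Sigma(C_\eta)$.

Let $W\subset H^0(L)$ be as in \ref{numerics}. Its limit
$V\subset H^0(\calL_0)\subset F_g[z]_{\le d}$ is $g$-admissible of
dimension $r+1$. The kernel of $\sfS^2W\to H^0(L^2)$ has a limit of
codimension at most $2d-g$ in $\sfS^2V$. We show $\mu_g(q)=0$ for
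every $q$ in this limit.

By (c), the section of $\calO(2)$ defined by $q$ vanishes on
$\P(\calL_0)$. Let $\mathbf u(z)$ be the vector formed by a basis of
$V$, and regard $q$ as a symmetric bilinear form. Then
$q(\mathbf u(z),\mathbf u(z))=0$, hence
$q(\mathbf u'(z),\mathbf u(z))=0$, and we have
$\langle q\rangle_{x,y}=2q(\mathbf u'(x),\mathbf u(y))$. If
$\lambda_i\lambda'_i\ne0$, both forms attached to the $i$-th node
therefore vanish on $q$, by \eqref{glue}. If $\lambda'_i=0$, then
$\mathbf u(\alpha_i)=0$, and so
$\langle q\rangle_{\beta_i,\alpha_i}=0$. In this case the fibre of
$\P(\calL_0)$ over the node is a line. In suitable coordinates
$(\xi:\xi')$ on it, $u\in V$ restricts to
$\xi u'(\alpha_i)+\xi'u(\beta_i)$. Since $q$ vanishes on this line,
$\langle q\rangle_{\alpha_i,\beta_i}=0$. The case $\lambda_i=0$ is
symmetric.
\end{proof}

%-------------------------------------------------------------------%

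\section{Removing a node}

Sections 3 to 6 are devoted to the proof of the following result.

\begin{thm}\label{alg}
Let $\kappa$ be an integer with $0\le\kappa\le\rho$ and
$\Delta\ge8(\kappa+1)^2$, and let $|M|=\rho-\kappa$. Then
$$\dim\mu_g(\sfS^2V)\>\ge\>2d+1-g$$
for every $g$-admissible subspace $V\subset F_g[z]_{\le d}$ of
dimension $r+1$.
\end{thm}

\begin{lab}
Let $V$ be $t$-admissible, and let $a_0<a_1<\cdots$ be the degrees of
its nonzero elements. We call $x_i=a_i-t$ the \emph{position} of the
index $i$, and we call
$$\eps(V)\>=\>t-|M\cap\{1,\dots,t\}|+\sum_i(x_i-i)$$
the \emph{excess} of $V$.
\end{lab}

\begin{lab}\label{first}
Let $t\ge1$. Put $\alpha=\alpha_t$ and $\delta=\beta_t/\alpha_t$, and
let $F$ be the algebraic closure of $F_{t-1}(\delta)$ in $F_t$. Fix a
place $\varphi\colon F_t\to F\cup\{\infty\}$ which is the identity on
$F$ and sends $\alpha$ to $\infty$. Scale $\lambda_t,\lambda'_t$ so
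that they are integral and their reductions $\lambda,\lambda'\in F$
are not both zero. Put
$$\theta_a\>=\>\lambda-\lambda'\delta^a\qquad(a\in\Z).$$
At most one $\theta_a$ is zero. We say that the index $i$ is
\emph{special} if $\theta_{a_i}=0$. Let $b_i=a_i$ if $i$ is special,
and $b_i=a_i-1$ otherwise. The $b_i$ increase weakly, and $b_i=b_j$
with $i\ne j$ implies $\theta_{b_i}=0$.

The $t$-th node is called \emph{rigid} if $t\in M$ or if there is a
special index, and \emph{free} otherwise. In the rigid case we may
scale so that
$$\theta_a\>=\>\delta^e-\delta^a,$$
where $e=-1$ if $t\in M$, and $e=a_i$ if $i$ is special. In particular
these two possibilities exclude each other.
\end{lab}

\begin{lab}\label{second}
Next let $\delta_0\in k$, to be specified in Section~5. Fix a place
$\psi\colon F\to F_{t-1}\cup\{\infty\}$ which is the identity on
$F_{t-1}$ and sends $\delta$ to $\delta_0$. Let $\bar V$ be the
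reduction of $V$ under the composite of $\varphi$ and $\psi$. It is
$(t-1)$-admissible, because the gluing conditions at the other nodes
are closed.

The filtration of $V$ by degree reduces to a complete flag in
$\bar V$. We can therefore choose integral elements $u_i\in V$ of
degree $a_i$ whose reductions $\bar u_i$ form a basis of $\bar V$ and
have pairwise distinct degrees $\bar a_i$. These degrees need not
increase with $i$. We scale $u_i$ so that its coefficient of
$z^{\bar a_i}$ is~$1$. Finally we put
$$v_b\>=\>z^b(\theta_{b+1}-\theta_bz).$$
\end{lab}

\begin{lem}\label{degrees}
For every $i$, the polynomial $\alpha^{-b_i}u_i(\alpha z)$ is integral
for $\varphi$, and $\bar a_i\le b_i$. If $\bar a_i=b_i$, define
$f_{b_i}=\theta_{b_i+1}u_i$. If in addition $i$ is special, define
also $f_{b_i-1}=-\theta_{b_i-1}\alpha^{-1}u_i$. Each polynomial $f_b$
obtained in this way from $u_i$ satisfies
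\begin{equation}\label{fb}
\varphi\bigl(\alpha^{-b}f_b(\alpha z)\bigr)=v_b,\qquad
\varphi(f_b)=\theta_{b+1}\,\varphi(u_i).
\end{equation}
\end{lem}

\begin{proof}
Write $a=a_i$ and $u_i=\sum_j\eta_jz^j$. If $i$ is special, then
$\alpha^{-a}u_i(\alpha z)$ reduces to $\varphi(\eta_a)z^a$, while
$v_a=\theta_{a+1}z^a$ and $v_{a-1}=-\theta_{a-1}z^a$. This gives all
assertions in that case. Otherwise, divide the gluing relation
$\sum_j\eta_j\alpha^j(\lambda_t-\lambda'_t\delta^j)=0$ by
$\alpha^{a-1}$. Since $\theta_a\ne0$, we find that $\alpha\eta_a$ is
integral and
$$\varphi(\alpha\eta_a)\,\theta_a+\varphi(\eta_{a-1})\,\theta_{a-1}=0.$$
Hence $\varphi(\eta_a)=0$, and $\theta_a\alpha^{1-a}u_i(\alpha z)$
reduces to $\varphi(\eta_{a-1})v_{a-1}$. If $\bar a_i=b_i$ then
$\eta_{a-1}=1$, which gives \eqref{fb}.
\end{proof}

\begin{lab}
We define the \emph{cost} $c\ge0$ of the passage from $V$ to $\bar V$
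by
$$c=\sum_i(b_i-\bar a_i)\text{ \ for a rigid node,}\qquad
c=1+\sum_i(b_i-\bar a_i)\text{ \ for a free node.}$$
It is immediate from the definitions that $\eps(\bar V)=\eps(V)-c$.
\end{lab}

\begin{cor}\label{excess}
Every $t$-admissible space $V$ satisfies
$$\sum_i(i-x_i)_+\le t\qquad\text{and}\qquad
0\le\sum_i(x_i-i)_+\le\eps(V).$$
\end{cor}

\begin{proof}
The excess is nonnegative for $t=0$, and hence for all $t$ by
induction. The indices with $x_i<i$ form an initial segment, so they
belong to a subspace $V'$ in the degree filtration of $V$. It is
$t$-admissible, and
$$0\le\eps(V')=t-|M\cap\{1,\dots,t\}|-\sum_i(i-x_i)_+
=\eps(V)-\sum_i(x_i-i)_+.\qedhere$$
\end{proof}

%-------------------------------------------------------------------%

\section{Configurations of products}

From now on $V$ is $t$-admissible of dimension $r+1$. By a \emph{pair}
we mean an unordered pair $\{i,j\}$ of indices, $i=j$ being allowed.
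Its \emph{level} is $x_i+x_j$. Distinct pairs of the same level are
disjoint. We write $\{i',j'\}\le\{i,j\}$ if $x_{i'}\le x_i$ and
$x_{j'}\le x_j$, possibly after interchanging $i'$ and $j'$. A
\emph{down-set} is a set of pairs that is closed under passing to
smaller pairs.

\begin{dfn}
A \emph{configuration} $(m,J,I,K)$ for $V$ consists of an integer $m$,
a down-set $J$ of pairs of level $\le m$, a set $I$ of pairs of level
$m+1$ such that $J\cup I$ is a down-set, and a linear subspace
$K\subset k^I$ whose vectors have coordinate sum zero.

Choose monic polynomials $\tilde u_i\in V$ of degree $a_i$, and put
$\tilde u_p=\tilde u_i\cdot\tilde u_j$ for $p=\{i,j\}$. The
\emph{span} of the configuration is the subspace $\Phi\subset\sfS^2V$
spanned by the $\tilde u_p$ with $p\in J$ and the
$\sum_py_p\tilde u_p$ with $y\in K$. Since $J\cup I$ is a down-set,
$\Phi$ does not depend on the choice of the $\tilde u_i$. The
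configuration is \emph{full} if $\dim\mu_t(\Phi)\ge m+t+1$. Its
\emph{surplus} and its \emph{codimension} are
$$\sigma=|J|+\dim K-(m+t+1),\qquad E=|I|-\dim K.$$
\end{dfn}

Note that $K$ is defined over the ground field $k$. It is through this
requirement that the independence of the nodes will be used.

Suppose that the set $I'$ of pairs of level $m$ in $J$ is nonempty,
and let $K'\subset k^{I'}$ consist of all vectors with sum zero. To
\emph{lower} the configuration is to replace it by
$(m-1,\,J\setminus I',\,I',\,K')$. This splits off one product by its
order at infinity, a device also used for products of binary forms in
\cite[\S\,4]{sch}.

\begin{lem}\label{lower}
Lowering decreases the surplus by $\dim K$ and makes the codimension
equal to~$1$. If the lowered configuration is full, so is the original
one.
\end{lem}

\begin{proof}
The first statement is a direct count. The new span is contained in
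$\Phi$, and it multiplies out to polynomials of degree less than
$m+2t$. On the other hand, $\Phi$ contains a product of degree exactly
$m+2t$.
\end{proof}

\begin{lem}\label{surplus}
A configuration with $m\ge0$ has surplus
$\sigma\le\lfloor(m+1)^2/4\rfloor$.
\end{lem}

\begin{proof}
For $\ell\ge0$ let $N(\ell)$ be the number of pairs of level
$\le\ell$. For the positions $0,\dots,r$ this number is at most
$\ell+1+\lfloor\ell^2/4\rfloor$. Moving one position $x$ to an
unoccupied position $x-1$ increases it by at most one. Indeed, a pair
can enter only if its positions were $x$ and $\ell+1-x$, or if they
were $x$ and $x$ with $\ell+1-x=x-1$, and these cases exclude each
other. By Corollary \ref{excess}, the positions $\min\{x_i,i\}$ are
reached after at most $t$ such moves. Therefore
$N(\ell)\le t+\ell+1+\lfloor\ell^2/4\rfloor$. The lemma follows, since
$|J|+\dim K\le\max\{N(m),\,N(m+1)-1\}$.
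\end{proof}

\begin{lab}\label{bad}
Let $t\ge1$ and let $(m,J,I,K)$ be a configuration for $V$. We are
going to construct one for $\bar V$. We keep the indices from
\ref{second}. The words \emph{new level} and \emph{new order} refer to
the positions $\bar x_i=\bar a_i-(t-1)$. Put $n=m+2t-1$, so that
$\bar a_i+\bar a_j=n$ means new level $m+1$.

If $c=0$ let $B=\varnothing$. If $c>0$ let
$$B\>=\>\bigl\{i\colon\ \theta_{b_i}=0,\text{ or }
\bar a_j\le\bar a_i<b_j\text{ for some }j\bigr\}.$$
At most $\sum_j(b_j-\bar a_j)$ indices satisfy the second condition,
and they include all $i$ with $\bar a_i<b_i$. At most one further
index satisfies the first. So $|B|\le c+1$ for a rigid node and
$|B|\le c$ for a free node. We claim
\begin{equation}\label{order}
i\notin B,\ \ \bar a_j<\bar a_i\quad\Longrightarrow\quad
b_j<b_i\ \text{ and }\ a_j<a_i.
\end{equation}
If $c=0$, this holds because $\bar a_j=b_j$ for all $j$. If $c>0$, the
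definition of $B$ gives $b_j\le\bar a_i=b_i$, and equality is excluded
by $\theta_{b_i}\ne0$.

Let $J^\flat=\{\{i,j\}\in J\colon b_i+b_j<n\}$, and let $\bar J$ be
the largest subset of $J^\flat$ that is a down-set for the new order.
If $c=0$ then $\bar J=J^\flat$. If $c>0$ then $B$ contains the special
index, if there is one. So \eqref{order} shows that $\bar J$ contains
every pair of $J$ that is disjoint from $B$.
\end{lab}

\begin{lab}\label{setP}
Let $P=I\cup(J\setminus J^\flat)$ if $c=0$. If $c>0$, let $P$ be the
set of pairs in $I$ that are disjoint from $B$. To each
$p=\{i,j\}\in P$ we attach two \emph{exponents} $a,b$ with $a+b=n$,
such that $f_a\cdot f_b$ is a nonzero multiple of $u_p:=u_i\cdot u_j$.

For $p\in I$ the exponents are $a_i-1$ and $a_j-1$. For
$p\in J\setminus J^\flat$ and $c=0$ they are $e$ and $n-e$. To justify
the latter, note that $a_i+a_j\le n+1$ and $b_i+b_j\ge n$. So one
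index, say $i$, is special, and either $j\ne i$ and $b_j=n-e$, or
$j=i$ and $n-e\in\{e,e-1\}$. In particular there is at most one such
pair. Put
$$w_p=\delta^a+\delta^b,\qquad
\begin{aligned}
R_p&=\theta_a\theta_b=\lambda^2+\lambda'^2\delta^n-\lambda\lambda'w_p,\\
T_p&=\theta_{a+1}\theta_{b+1}
=\lambda^2+\lambda'^2\delta^{n+2}-\lambda\lambda'\delta w_p.
\end{aligned}$$
We have $R_p\ne0$ if and only if $p\in I$. For $c>0$ this follows from
the definition of $B$. For $c=0$ it holds because the $b_i=\bar a_i$
are distinct and nonnegative, so that no $a_i$ equals $e+1$. Distinct
pairs in $P$ have disjoint sets of exponents. Hence the $w_p$ are
distinct, and at most one $T_p$ is zero.

Regarding vectors as extended by zero where necessary, define
\begin{align*}
X&=\bigl\{x\in F^P\colon(R_px_p)_{p\in P\cap I}\in K\otimes F\bigr\},\\
X_0&=\Bigl\{x\in X\colon\sum x_p=\sum w_px_p=0\Bigr\},\\
Y&=\bigl\{(T_px_p)_{p\in P}\colon x\in X_0\bigr\}.
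\end{align*}
Let $\bar Y\subset F_{t-1}^P$ be the reduction of $Y$ under $\psi$.
\end{lab}

\begin{prop}\label{descent}
Assume $X_0\ne X$. Then $\dim Y=\dim X-1$. Let
$\bar I\subset\{p\in P\colon T_p\ne0\}$, and let
$\bar K\subset k^{\bar I}$ be a subspace contained in $\bar Y$. Then
$(m,\bar J,\bar I,\bar K)$ is a configuration for $\bar V$. If it is
full, so is $(m,J,I,K)$.
\end{prop}

\begin{proof}
The form $\sum R_px_p$ vanishes on $X$ and is a nontrivial combination
of $\sum x_p$ and $\sum w_px_p$. So $X_0$ has codimension one in $X$.
The map $X_0\to Y$ is injective, since at most one $T_p$ vanishes and
$\sum x_p=0$ on $X_0$. The formula for $T_p$ shows that the vectors of
$Y$, and hence those of $\bar K$, have sum zero.

If $p=\{i,j\}\in\bar I$, its exponents are $b_i=\bar a_i$ and
$b_j=\bar a_j$, so it has new level $m+1$. By \eqref{order}, the pairs
strictly below $p$ in the new order lie in $J^\flat$. They form a
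down-set, so they lie in $\bar J$. Thus we have a configuration for
$\bar V$. Let $\bar\Phi$ be its span. It remains to show
$\dim\mu_t(\Phi)\ge1+\dim\mu_{t-1}(\bar\Phi)$.

We first claim that there is an $F$-linear map
$\Lambda_0\colon\sfS^2F[z]\to F^2$ with
$\Lambda_0(v_a\cdot v_b)=(1,\,\delta^a+\delta^b)$ whenever $a+b=n$,
and that it can be chosen to factor through multiplication together
with the forms $\langle\ \rangle_{1,\delta}$ and
$\langle\ \rangle_{\delta,1}$. For the first component note that
$$(v_av_b)(1)=\lambda'^2\delta^n(1-\delta)^2,\qquad
(v_av_b)(\delta)=\lambda^2\delta^n(1-\delta)^2.$$
If $\lambda\lambda'\ne0$, the second component is obtained from the
first and from the coefficient $\theta_a\theta_b$ of $z^{n+2}$ in
$v_av_b$. In the remaining cases we use
\begin{align*}
\langle v_a\cdot v_b\rangle_{1,\delta}
&=-\lambda^2(1-\delta)(\delta^a+\delta^b)&&\text{if }\lambda'=0,\\
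\langle v_a\cdot v_b\rangle_{\delta,1}
&=\lambda'^2\delta^n(1-\delta)(\delta^a+\delta^b)&&\text{if }\lambda=0.
\end{align*}
This proves the claim. Extend scalars to $F_t$ and put
$\Lambda(u\cdot v)=\alpha^{-n}\Lambda_0(u(\alpha z)\cdot v(\alpha z))$.
Then $(\mu_{t-1},\Lambda)$ factors through $\mu_t$.

We apply $(\mu_{t-1},\Lambda)$ to elements of $\Phi$ and reduce under
$\varphi$. For $p\in\bar J$ we have $u_p\in\Phi$. Since
$p\in J^\flat$, Lemma \ref{degrees} shows that its image reduces to
$$\bigl(\mu_{t-1}(\varphi(u_p)),\ 0,\ 0\bigr).$$
For $p\in P$ with exponents $a,b$ put $q_p=f_a\cdot f_b$. If
$p\notin I$ then $q_p\in\Phi$. If $p\in I$, let $l_p$ be the leading
coefficient of $f_af_b$. By \eqref{fb}, $\alpha^2l_p$ reduces to
$R_p\ne0$. For $x\in X$, therefore,
$$\sum_{p\in P\cap I}\frac{R_px_p}{\alpha^2l_p}\,q_p
+\sum_{p\in P\setminus I}x_pq_p$$
is an element of $\Phi$ in which the coefficient of $q_p$ reduces to
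$x_p$. Again by \eqref{fb}, its image reduces to
$$\Bigl(\mu_{t-1}\Bigl(\sum T_px_p\,\varphi(u_p)\Bigr),\
\sum x_p,\ \sum w_px_p\Bigr).$$
As $X_0\ne X$, we get $\dim\mu_t(\Phi)\ge1+\dim\mu_{t-1}(\Phi_1)$,
where $\Phi_1$ is spanned by the $\varphi(u_p)$ with $p\in\bar J$ and
the $\sum y_p\varphi(u_p)$ with $y\in Y$. The $\bar u_i$ are monic, so
the reduction of $\Phi_1$ under $\psi$ contains $\bar\Phi$. Hence
$\dim\mu_{t-1}(\Phi_1)\ge\dim\mu_{t-1}(\bar\Phi)$.
\end{proof}

%-------------------------------------------------------------------%

\section{Specializing the ratio}

We now choose $\delta_0$ so that Proposition \ref{descent} applies
with a large space $\bar K$. A subspace of $F^P$ that is defined over
$k(\delta)$ has a reduction that is defined over $k$, and this will be
used for both kinds of nodes.

\begin{lem}\label{roots}
Let $e,n\in\Z$, and consider a finite nonempty set of unordered pairs
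of integers $\{a,b\}$ with $a+b=n$ and $a,b\ne e$. Then there is a
root of unity at which exactly one of the Laurent polynomials
$(\delta^e-\delta^a)(\delta^e-\delta^b)$ vanishes.
\end{lem}

\begin{proof}
Let $N$ be the largest distance from $e$ to a member of one of the
pairs. At a primitive $N$-th root of unity, the polynomials that
vanish are those whose pair contains $e+N$ or $e-N$. If both numbers
occur, their partners give $|n-2e\pm N|\le N$. Then $n=2e$, so the two
numbers lie in the same pair.
\end{proof}

\begin{lem}\label{rigid}
Let the node be rigid.
\begin{itemize}
\item[(a)]
For any $\delta_0$, the space $\bar Y$ is defined over $k$. If $K$
contains a nonzero vector supported on $P$, then $X_0\ne X$.
\item[(b)]
If $K\ne0$, we can choose $\delta_0$ such that the following holds
whenever $c=0$. There is $p_1\in P$ with $y_{p_1}=0$ for all
$y\in\bar Y$, and with $T_p\ne0$ for all $p\ne p_1$.
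\end{itemize}
\end{lem}

\begin{proof}
(a)
Since $\theta_a=\delta^e-\delta^a$, the space $Y$ is defined over
$k(\delta)$. Let $0\ne y\in K$ be supported on $P$. By Lemma
\ref{roots}, applied to the exponents of the pairs in its support, the
rational function $\sum y_p/R_p$ of $\delta$ has a pole. So it is
nonzero, and the vector $(y_p/R_p)$ lies in $X\setminus X_0$.

(b)
The exponents that the pairs in $P$ will have in the event $c=0$ are
determined by the configuration and the $b_i$. So they are known
before $\delta_0$ is chosen. If $T_{p_1}=0$ for one of these pairs,
any $\delta_0$ will do. Otherwise Lemma \ref{roots}, with $e-1$ in
place of $e$, gives a root of unity $\delta_0$ at which exactly one
$T_{p_1}$ vanishes. Every $y\in Y$ satisfies
$y_{p_1}=-\sum_{p\ne p_1}(T_{p_1}/T_p)y_p$, and the coefficients on
the right reduce to zero.
\end{proof}

At a free node, $\lambda$ and $\lambda'$ may depend on all the
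remaining nodes. The next lemma removes this dependence.

\begin{lem}\label{free}
Let the node be free and let $\delta_0=0$. Assume that $|P|\ge2E+3$,
or that $E=1$ and $|P|\ge2$. Then $X_0\ne X$, and there are
$\bar I\subset P$ and a subspace $\bar K\subset k^{\bar I}$ contained
in $\bar Y$ with
$$|\bar I|-\dim\bar K\le E+1,\qquad\dim\bar K\ge|P|-3E-4.$$
\end{lem}

\begin{proof}
Since $c>0$, we have $P\subset I$ and $R_pT_p\ne0$ for all $p\in P$.
Suppose first that $E=1$ and $2\le|P|\le4$. Then $X$ contains a vector
with exactly two nonzero entries. It is not in $X_0$, as the $w_p$ are
distinct, and we can take $\bar I=\varnothing$. So let $|P|\ge2E+3$.

The place $\psi$ comes from an absolute value on $F$ which is trivial
on $F_{t-1}$ and has $|\delta|<1$. Write $x\sim y$ if $x/y$ reduces
to~$1$. Define $\nu\in[-\infty,\infty]$ by
$|\lambda/\lambda'|=|\delta|^\nu$. Then
$\theta_a\sim-\lambda'\delta^a$ for $a<\nu$, and $\theta_a\sim\lambda$
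for $a>\nu$. Delete from $P$ the pairs, at most two, that have an
exponent in $[\nu-1,\nu]$, and call the rest $P'$. Divide $P'$ into
two classes: a pair with exponents $a\le b$ is \emph{outer} if
$a<\nu<b$, and \emph{inner} otherwise. As $a+b=n$, the exponents of
all inner pairs lie on the same side of $\nu$. Consequently
$$D_p:=T_p/R_p\sim\delta^{j_p},$$
where $j_p$, the number of exponents of $p$ below $\nu$, is constant
on each class.

Put $\pi_p=w_p$ if $\lambda\lambda'=0$, and $\pi_p=1/R_p$ otherwise.
Since the vectors of $K$ have sum zero, the vector $(y_p/R_p)\in X$
lies in $X_0$ if and only if $\sum\pi_py_p=0$. We claim that, after
subtracting a suitable constant on each class, the $\pi_p$ become
nonzero elements $\pi'_p$ whose absolute values are distinct within
each class. If $\lambda\lambda'=0$ this is clear from
$|w_p|=|\delta|^a$. Otherwise $|R_p|=|\lambda\lambda'\delta^a|$ for
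outer pairs, so nothing needs to be subtracted there. For inner pairs
$|\lambda\lambda'w_p|<|R_p|$. Hence
$R_p\sim R:=\lambda^2+\lambda'^2\delta^n$, and we can take
$$\pi'_p=\frac1{R_p}-\frac1R\sim\frac{\lambda\lambda'w_p}{R^2}.$$

Let $K'\subset K$ consist of the vectors supported on $P'$ with sum
zero on each class. Put $\ell_p=\pi'_p/D_p$, let
$\ell(y)=\sum\ell_py_p$, and let $D$ be the diagonal matrix with
entries $D_p$. By what was just said, $Y$ contains the kernel of
$\ell$ on $D(K'\otimes F)$, and $X_0\ne X$ if $\ell$ is nonzero on
that space.

Let $N\subset P'$ be a set of $2E+1$ pairs with the largest values of
$|\ell_p|$, and put $\bar I=P'\setminus N$. Some $E+1$ pairs of $N$
lie in one class. They support a nonzero vector of $K$, which then
lies in $K'$ and has at least two nonzero entries. Let $y^0$ be its
image under $D$, scaled so that all nonzero entries have absolute
value~$1$. The $|\ell_p|$ are distinct on the support of $y^0$.
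Therefore $\ell(y^0)\ne0$, and $|\ell(y^0)|>|\ell_p|$ for all
$p\in\bar I$. In particular $X_0\ne X$.

Let $K''=K'\cap k^{\bar I}$. If $y\in D(K''\otimes F)$ is integral,
the vector $y-\ell(y)\ell(y^0)^{-1}y^0$ lies in $Y$ and has the same
reduction as $y$. So $\bar Y$ contains the reduction of
$D(K''\otimes F)$. This reduction does not change when $D_p$ is
replaced by $\delta^{j_p}$, and so it is defined over $k$. Let
$\bar K$ be the space of its $k$-points. Then
$\dim\bar K=\dim K''\ge|\bar I|-E-1$ and $|\bar I|\ge|P|-2E-3$.
\end{proof}

%-------------------------------------------------------------------%

\section{Induction on the number of nodes}

Let $\kappa$ and $M$ be as in Theorem \ref{alg}. By \ref{numerics} we
have
$$r\>\ge\>h\>\ge\>4\kappa+4.$$
For a $t$-admissible space $V$ of dimension $r+1$ put
$\gamma=\kappa-\eps(V)$. Corollary \ref{excess} gives
$\gamma\le\kappa$.

\begin{lem}\label{thick}
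Assume $\sum_i(i-s-x_i)_+\le\gamma$. If
$2\kappa+4\le\ell\le2h-2\kappa-4$, there are at least $\kappa+3$ pairs
of level $\ell$.
\end{lem}

\begin{proof}
For a set $S$ of integers contained in an interval $[A,A']$ we have
$$|S\cap(\ell-S)|\>\ge\>2|S|-(A'-A+1)-|\ell-A-A'|.$$
Put $\eps=\eps(V)$. The numbers $x_i-i$ increase weakly, so the
hypothesis and Corollary \ref{excess} imply
$$x_0,\dots,x_{r-\eps}\in[-s-\gamma,\,r-\eps],\qquad
x_\gamma,\dots,x_r\in[\gamma-s,\,r+\eps].$$
For these two sets the lower bound is $h+1-\kappa-|\ell-h\pm\kappa|$.
For one of the two signs we have
$|\ell-h\pm\kappa|\le\max\{\kappa,\,h-3\kappa-4\}=h-3\kappa-4$. So
there are at least $2\kappa+5$ ordered pairs of level $\ell$.
\end{proof}

For a finite set $U\subset\Z$ and $x\in\Z$, let $U(x)$ be the least
integer $\ge x$ that is not in $U$. This function is weakly
increasing, and $U(x)\le x+|U|$.

\begin{prop}\label{induction}
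Let $V$ be $t$-admissible of dimension $r+1$, let $(m,J,I,K)$ be a
configuration for $V$, and let $U\subset\Z$. Assume:
\begin{itemize}
\item[(i)]
$\sum_i(i-s-x_i)_+\le\gamma$;
\item[(ii)]
$|U|\le\gamma$, and $J$ contains every pair with
$U(x_i)+U(x_j)\le m$;
\item[(iii)]
$0\le m\le2h-2\kappa-4$;
\item[(iv)]
$E\le\gamma+1$;
\item[(v)]
$\sigma\ge7(\kappa+1)^2-(4\kappa+10)\gamma$.
\end{itemize}
Then the configuration is full.
\end{prop}

\begin{proof}
By (v) we have $\sigma\ge3\kappa^2+4\kappa+7>(\kappa+2)(\kappa+3)$. So
Lemma \ref{surplus} gives $m\ge2\kappa+5$. By (ii), a pair of level
$\le m$ lies in $J$ if its positions avoid $U$. Hence Lemma
\ref{thick} shows:
\begin{equation}\label{many}
\text{$J$ has at least $\kappa+3-\gamma$ pairs on each level from
$2\kappa+4$ to $m$.}
\end{equation}
In particular the configuration can be lowered twice, and doing so
preserves (i)--(iv).

We use induction on $t$. For $t=0$ we have $x_i\ge i$ for all $i$, and
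$x_i=i$ for $i\le r-\kappa$. So $0,\dots,2\kappa+4$ are positions.
Since the down-set $J$ contains a pair of level $2\kappa+4$, it
contains pairs of all smaller nonnegative levels. Together with
\eqref{many} this gives products of every degree $0,\dots,m$, so the
configuration is full.

Let $t\ge1$. If $K=0$ we lower the configuration. This does not change
$\sigma$, and afterwards $K\ne0$ by \eqref{many}. Now choose
$\delta_0$ by Lemma \ref{rigid}(b) if the node is rigid, and let
$\delta_0=0$ if it is free. This determines $\bar V$, $c$ and $B$. The
value of $\gamma$ for $\bar V$ is $\gamma+c$, so $\gamma+c\le\kappa$.
After lowering at most once more, we shall apply Proposition
\ref{descent} and check (i)--(v) for $(m,\bar J,\bar I,\bar K)$. In
view of Lemma \ref{lower}, this will complete the proof.

\emph{Conditions (i)--(iii).}
Condition (iii) is clear. Put $x'_i=b_i-(t-1)$. These numbers increase
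weakly and satisfy $x_i\le x'_i\le x_i+1$, $\bar x_i\le x'_i$ and
$\sum(x'_i-\bar x_i)\le c$. The last two inequalities remain true when
the $\bar x_i$ are arranged in increasing order, and (i) follows for
$\bar V$. Let
$$\bar U\>=\>U\cup\bigcup_i\{x\in\Z\colon\bar x_i\le x<x'_i\}.$$
Then $|\bar U|\le\gamma+c$ and
$\bar U(\bar x_i)\ge\max\{x'_i,\,U(x_i)\}$. So the pairs with
$\bar U(\bar x_i)+\bar U(\bar x_j)\le m$ lie in $J^\flat$. They form a
down-set for the new order, and hence lie in $\bar J$. This is (ii).

\emph{Conditions (iv) and (v) for $c=0$.}
The node is rigid. By Lemma \ref{rigid} we may take
$\bar I=P\setminus\{p_1\}$, and for $\bar K$ the space of $k$-points
of $\bar Y$. With $j=|J\setminus J^\flat|$ we have
$$|\bar J|=|J|-j,\qquad|\bar I|=|I|+j-1,\qquad
\dim\bar K=\dim K+j-1.$$
So $E$ and $\sigma$ are unchanged.

\emph{Conditions (iv) and (v) for $c>0$.}
We have $|I|\le|P|+|B|$ and $E\le\gamma+1\le\kappa$. If we lower, then
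afterwards $E=1$, and \eqref{many} gives
$|P|\ge\kappa+3-\gamma-|B|\ge2$. Every pair in $J\setminus\bar J$
meets $B$ (see \ref{bad}). Its new level is at most $m+2$, and is
greater than $m-2\kappa$ by (ii) for $\bar V$. Therefore
\begin{equation}\label{lossJ}
|J\setminus\bar J|\>\le\>(2\kappa+2)|B|.
\end{equation}

Let the node be rigid. If $|P|\le E$ we lower, which decreases
$\sigma$ by $|I|-E\le|B|$. Now $\dim X\ge|P|-E\ge1$, so Lemma
\ref{rigid}(a) applies. Take $\bar I=P$, and for $\bar K$ the space of
$k$-points of $\bar Y$. Then
$$\dim\bar K\>\ge\>|P|-E-1\>\ge\>\dim K-|B|-1.$$
The codimension has grown by at most one, which gives (iv). By
\eqref{lossJ}, the total decrease of $\sigma$ is at most
$$(2\kappa+4)|B|\>\le\>(2\kappa+4)(c+1)\>\le\>(4\kappa+10)c.$$

Let the node be free. If $|P|\le2E+2$ we lower, which decreases
$\sigma$ by at most $|B|+E+2$. Now Lemma \ref{free} applies. It gives
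(iv), and it gives $\dim\bar K\ge\dim K-|B|-2E-4$, where $E=1$ if we
have lowered. Apart from \eqref{lossJ}, the decrease of $\sigma$ is
therefore at most $2|B|+\max\{\kappa+7,\,2\kappa+3\}$. Since
$\kappa\ge1$ and $|B|\le c$, the total decrease is at most
$$(2\kappa+4)c+2\kappa+6\>\le\>(4\kappa+10)c.$$
In both cases (v) holds for $\bar V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
From $a_r\le d$ we get $x_i\le i-s$ for all $i$. The definition of the
excess gives $\sum_i(i-s-x_i)=\gamma$, which is (i). As the summands
decrease weakly, $x_i=i-s$ for $i\ge\kappa$. So $h$ is the largest
position, and $h-j$ is a position for $0\le j\le r-\kappa$. For these
$j$ the number of pairs of level $2h-j$ is therefore at least~$1$ and
at most $\lfloor j/2\rfloor+1$.

Consider the configuration with $m=2h$ and $I=\varnothing$ in which
$J$ is the set of all pairs. Its span is $\sfS^2V$ and its surplus is
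$\Delta$. We have to show that it is full. Lower it $2\kappa+4$ times.
This decreases the surplus by at most
$$\sum_{j=0}^{2\kappa+2}\lfloor j/2\rfloor\>=\>(\kappa+1)^2.$$
The result satisfies (i)--(v) with $U=\varnothing$. The theorem now
follows from Proposition \ref{induction} and Lemma \ref{lower}.
\end{proof}

%-------------------------------------------------------------------%

\section{Projective normality on general curves}

We keep the assumptions of \ref{numerics}. Recall that $W^r_d(C)$ has
dimension $\rho$ when $C$ is general \cite{gh}.

\begin{thm}\label{main}
For a general curve $C$ of genus $g$ we have
$$\dim\Sigma(C)\>\le\>\rho-\bigl\lfloor\sqrt{\Delta/8}\,\bigr\rfloor,$$
a negative bound meaning that $\Sigma(C)$ is empty.
\end{thm}

\begin{proof}
We may assume $\Delta\ge8$. Let
$\kappa=\min\{\rho,\,\lfloor\sqrt{\Delta/8}\rfloor-1\}$. Lemma
\ref{reduce} and Theorem \ref{alg} show that
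$\dim\Sigma(C_\eta)<\rho-\kappa$. In a family of smooth curves, the
sets $\Sigma(C)$ are the fibres of a closed subset of the relative
Picard scheme, namely the image of a degeneracy locus in the proper
scheme of linear series. So the condition $\dim\Sigma(C)<\rho-\kappa$
is open on the moduli space of curves. It holds at one geometric
point, and hence on a dense open subset.
\end{proof}

\begin{cor}\label{normal}
Let $C$ be a general curve of genus $g$, and assume
$\Delta\ge8(\rho+1)^2$. Then every $g^r_d$ on $C$ is complete, and its
multiplication maps $\nu_n$ are surjective for all $n\ge1$. In
particular, the strong maximal rank conjecture holds for $(g,r,d)$ in
all degrees. The hypothesis is satisfied whenever
$$d>g+\frac r2\qquad\text{and}\qquad r>16(\rho+1)^2+2\rho.$$
\end{cor}

\begin{proof}
Let $(L,W)$ be a $g^r_d$ on $C$. We have $r\ge h\ge4\rho+4$ by
\ref{numerics}. The Brill--Noether number $\rho-(r+s+2)$ of a
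$g^{r+1}_d$ is thus negative, so $W=H^0(L)$ and $h^1(L)=s$. By Theorem
\ref{main}, $\nu_2$ is surjective. Since $L^2$ has no base points,
neither has $L$.

For base point free $L$ and any line bundle $L'$ with
$h^1(L'\otimes L^{-1})\le h^0(L)-2$, the map
$H^0(L)\otimes H^0(L')\to H^0(L\otimes L')$ is surjective
\cite[Theorem 4.e.1]{gr}. This applies to $L'=L^n$ for every $n\ge2$,
because $h^1(L^{n-1})\le s\le r-1$. Hence all $\nu_n$ are surjective.
For $n\ge2$ their kernels have dimension at least $\Delta\ge\rho$, so
emptiness of the failure loci is what the conjecture predicts. For the
last statement, note that \eqref{delta} gives $2\Delta\ge r-1-2\rho$
when $2h>r$.
\end{proof}

\begin{rem}\label{sharp}
Let $g\ge4$, $r=g$ and $d=2g$, so that $\rho=g$ and $\Delta=g(g-3)/2$.
For distinct points $x,y\in C$, the line bundle $L=\omega_C(x+y)$ does
not separate $x$ and $y$, while $L^2$ does. Thus $\Sigma(C)$ contains
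a surface, and its codimension is at most $g-2\le\sqrt{2\Delta}$. So
the square root in Theorem \ref{main} and the square in Corollary
\ref{normal} are unavoidable for statements that involve only $\Delta$
and $\rho$. A proof of the remaining cases of the conjecture will have
to use the hypothesis $\rho<r-2$.
\end{rem}

%===================================================================%

\end{document}
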